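\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Prob}[Thm]{Problem}
\theoremstyle{definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\st}{\mathfrak{s}}
\newcommand{\XS}{\overline{X}^{\rm SBB}}
\newcommand{\XT}{\overline{X}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\area}{\operatorname{area}}

\begin{document}

\title[Canonical models of orthogonal modular varieties]
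{Canonical models of orthogonal modular varieties\\ with branch divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every orthogonal modular variety of sufficiently large dimension is an open subset of its canonical model, and that this model is the canonical modification of the Satake-Baily-Borel compactification. The bound on the dimension is independent of the lattice and of the arithmetic group, which may contain reflections. The proof constructs a plurisubharmonic substitute for special reflective modular forms. We also show that the conclusion still fails in dimension $250$.
\end{abstract}

\maketitle

\section{Introduction}

We determine the canonical models, in the sense of birational geometry, of all orthogonal modular varieties of large dimension. There is an absolute constant $n_0$ such that, for every rational quadratic space of signature $(2,n)$ with $n\ge n_0$ and every arithmetic subgroup of its orthogonal group, the canonical model of the modular variety $X$ is the canonical modification of its Satake-Baily-Borel compactification (see Theorem \ref{main}). In particular, pluricanonical forms embed the whole of $X$, including its branch divisors.

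Most of the work on birational types of modular varieties concerns the Kodaira dimension. Tai \cite{Tai}, Freitag \cite{Freitag} and Mumford \cite{Mum83} treated $\mathcal{A}_g$. In the orthogonal case, following Kond\={o} \cite{Kondo} and Gritsenko-Hulek-Sankaran \cite{GHS}, Ma \cite{Ma} proved that $X$ is always of general type for $n\ge 108$; see \cite{HM, MS} for recent progress. Much less is known about the next question, which asks what the canonical model is. Shepherd-Barron \cite{SB} answered it for $\mathcal{A}_g$ with $g\ge 12$, and Bakker-Tsimerman \cite{BT} for smooth toroidal compactifications of ball quotients of dimension at least $6$. In neither case is there a branch divisor in the interior.

Branch divisors contribute negatively to the canonical class. Maeda-Odaka \cite{MO} controlled this contribution when the ramification divisor is, up to a multiple, the divisor of one modular form, which they call special reflective. The Satake-Baily-Borel compactification is then Fano, Calabi-Yau or a log canonical model. However, such forms are rare (cf.\ \cite{Ma, LW}). In general, volume estimates as in \cite{Ma} show that the branch divisor is small on average. This gives bigness, but ampleness requires control along every curve, and about $n^2$ mirrors can pass through one point.

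Our idea is to replace the modular form by a function which behaves like the logarithm of its Petersson norm. We call it a reflective potential, and show that it exists, with weight $3n/4$, for every group (Theorem \ref{potential}). We start from a sum of truncated logarithms over all mirrors. Potentials supported near a cusp or near a totally geodesic subvariety were used in \cite{HT, BT}; the difficulty here is that the supports overlap with unbounded multiplicity. On a large root system, we write the Levi form as the energy of a configuration of points in the plane for a positive definite kernel, minus its diagonal terms. This device goes back to Onsager \cite{Ons}. Near a one-dimensional cusp we restore the diagonal terms by adding isotropic vectors, in the way imaginary roots enter a denominator formula. The potential gives no positivity on curves in the boundary, and we handle those by adjunction \cite{FH}.

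As an application, we obtain modular forms of low weight which cut out exactly the mirrors near any given point (Corollary \ref{forms}). In section \ref{Ex.sec} we discuss even unimodular lattices. They show that $n_0>250$, so the main theorem fails for many varieties of general type. They also show how the naked cusps of \cite{MO} appear on the canonical model. We do not compute a value of $n_0$.

\section{Main results and proofs}

In this section we state the results and deduce them from the existence of reflective potentials, which is proved in section \ref{Pot.sec}.

\subsection{Convention and Notation}

We work over $\C$ and follow \cite{KM} for birational geometry.
\begin{itemize}
\item $L$ is a lattice of signature $(2,n)$ with $n\ge 9$, $V:=L\otimes\R$, and $\D$ is a component of $\{[z]\in\mathbb{P}(V_\C)\mid (z,z)=0,\ (z,\bar z)>0\}$.
\item $\Gamma\subset O^+(L)$ has finite index. Every arithmetic subgroup of $O^+(L\otimes\Q)$ is of this form after changing $L$. We may and do assume $-1\in\Gamma$.
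\item $X:=\Gamma\backslash\D$, and $\XS$ is its Satake-Baily-Borel compactification. Its $1$-cusps come from rational isotropic planes $I\subset V$.
\item A \emph{root} is a vector $r\in V$ with $(r,r)=-2$ whose reflection $\sigma_r(x)=x+(x,r)r$ lies in $\Gamma$. It need not lie in $L$. The set of roots is $\Phi$. The union $R\subset\D$ of the mirrors $r^\perp$ is the ramification divisor of $\D\to X$ \cite{GHS}.
\item $\lambda$ is the $\Q$-line bundle of modular forms of weight one. It is ample on $\XS$, and its pullbacks are also written $\lambda$. The curvature of the Petersson metric is $\omega:=-dd^c\log(z,\bar z)$, where $dd^c\log|f|^2=[f=0]$.
\item $\XT$ is a projective toroidal compactification with canonical quotient singularities and no branch divisor in the boundary (\cite{GHS}, \cite[Appendix]{Ma}; see \cite{Ma.irr} for the role of $-1$). If $\Delta$ is its boundary and $B$ is the closure of the branch divisor, then
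\[K_{\XT}\sim_\Q n\lambda-\tfrac12B-\Delta .\]
In the toroidal charts, $q$ and $f_R$ denote reduced local equations of the boundary and of the closure of $R$.
\item $Y\to\XS$ is the \emph{canonical modification}, i.e., the relative canonical model of $\XT$ over $\XS$. It exists by \cite{BCHM}. The variety $Y$ has canonical singularities, $K_Y$ is ample over $\XS$, and $Y\to\XS$ is an isomorphism over $X$.
\end{itemize}

\subsection{Reflective potentials}

The general fiber of $\XT$ over a $1$-cusp $I$ is a finite quotient of an abelian variety, and $-\Delta$ is ample on it. Let $\nu_I$ be the least $\nu\ge1$ such that $-\frac12B-\nu\Delta$ is nef on this fiber.

\begin{Def}\label{def}
A \emph{reflective potential} of weight $t$ is a $\Gamma$-invariant function $u\colon\D\to[-\infty,0]$ with the following properties.
\begin{enumerate}[(i)]
\item Locally on $\D$, the function $u-\log|f_R|^2$ is continuous, and $dd^cu+t\omega\ge[R]$.
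\item Near a general point of each component of $\Delta$, we have $u\le\log|q|^2+O(1)$.
\item Near each point of $\XT$ over a $1$-cusp $I$, we have
\[u\ge\log|f_R|^2+\frac{n}{400}\,\nu_I\log|q|^2-O(1).\]
\end{enumerate}
\end{Def}

\begin{Thm}[Existence of reflective potentials]\label{potential}
There is an absolute constant $n_0$ such that, for all $L$ and $\Gamma$ with $n\ge n_0$, there is a reflective potential of weight $3n/4$.
\end{Thm}

\subsection{Main general results and proofs}

\begin{Thm}[Canonical models]\label{main}
If $n\ge n_0$, then $K_Y$ is ample. Thus the canonical model of $X$ is the canonical modification of $\XS$, and it contains $X$ as an open subset.
\end{Thm}

We first turn the potential into divisors. Put $P:=K_Y-\frac n4\lambda$, and let $Y^\circ\subset Y$ be the complement of the fibers over the $0$-cusps.

\begin{Lem}\label{divisors}
Let $n\ge n_0$, and let $H$ be an ample $\Q$-divisor on $Y$.
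\begin{enumerate}[(i)]
\item The stable base locus of $P+H$ is disjoint from $X$.
\item There is an effective $\Theta\sim_\Q P+H$ such that $(Y,\frac{200}{n}\Theta)$ is klt on $Y^\circ$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $X'\to X$ be the Galois cover given by a neat normal subgroup of finite index, with Galois group $G$. Take a smooth projective $G$-equivariant compactification $Z$ of $X'$, with simple normal crossing boundary $\Delta_Z$ and with morphisms $\pi\colon Z\to Y$ and $\bar\pi\colon Z\to\XT$. Then $\bar\pi^*K_{\XT}=\pi^*K_Y+E_1$, where $E_1\ge0$ is $\pi$-exceptional. Let $R_Z$ be the closure of the image of $R$ in $Z$, and define $E$ by
\[R_Z+E=\bar\pi^*(\tfrac12B+\Delta)+E_1 .\]
Then $E$ is effective with support $\Delta_Z$, and $\pi^*K_Y=n\lambda-R_Z-E$. Write $\pi^*K_Y=K_Z+\Delta'$. Since $(\XT,\frac12B+\Delta)$ is log canonical, we have
\begin{equation}\label{crepant}
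\Delta'\le\Delta_Z-E.
\end{equation}

We claim that over a $1$-cusp $I$,
\begin{equation}\label{Elower}
R_Z+E\ge\bar\pi^*(\tfrac12B+\nu_I\Delta).
\end{equation}
For divisible $j$, the sheaf $\OO_Z(-j(R_Z+E))$ is generated, locally over $\XS$, by functions whose divisors on $\XT$ are at least $j(\frac12B+\Delta)$. Let such a function have order exactly $j\nu$ along $\Delta$. Its leading coefficient shows that $-\frac12B-\nu\Delta$ is $\Q$-effective on the general fiber. An effective divisor on an abelian variety is nef, so $\nu\ge\nu_I$. This proves \eqref{Elower}.

Let $u$ be as in Theorem \ref{potential}, and multiply the Petersson metric on $\frac{3n}{4}\lambda$ by $e^{-u}$. The local weights of the Petersson metric are $O(\log|\log|q||)$ at the boundary \cite{Mum77}. Hence, by Definition \ref{def} (i) and (ii), the new metric extends to $\XT$ with curvature at least $[\frac12B+\Delta]$. Removing this divisor and pulling back, we get a semipositive singular metric on $\pi^*P+E_1$. Its curvature dominates $[E_1]$. Indeed, $E_1$ has image of codimension at least two in the Stein factorization of $\pi$, and plurisubharmonic functions on a normal variety extend across such sets.

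We thus obtain a semipositive singular metric on $\pi^*P$, whose weights $\varphi$ are continuous on $X'$. By Definition \ref{def} (iii) and \eqref{Elower}, locally on $Z^\circ:=\pi^{-1}(Y^\circ)$ we have
\[\varphi\ge\frac{n}{300}\log|f_E|^2-O(1),\]
where $f_E$ is a local equation of the $\Q$-divisor $E$.

By Siu's uniform global generation theorem \cite{Siu}, there is an ample $A_0$ on $Z$ such that $\OO_Z(A_0+j\pi^*P)\otimes\mathcal{J}(j\varphi)$ is globally generated whenever $j>0$ and $jP$ is Cartier. Here $\mathcal{J}$ denotes the multiplier ideal. As $\pi$ is finite over $X$, there is an ample $H_0$ on $Y$ such that $\pi^*H_0-A_0$ has no base point in $X'$. For $j$ large and divisible, $jH-H_0$ is free. For such $j$, therefore, the base ideal of $|j\pi^*(P+H)|$ contains $\OO_Z(-\frac{jn}{250}E)$ on $Z^\circ$.

Let $\Theta_Z$ be a general member of this system. The average of the $G$-translates of $\Theta_Z/j$ equals $\pi^*\Theta$ for an effective $\Theta\sim_\Q P+H$. As $\Theta_Z$ avoids any given $G$-orbit in $X'$, we get (i).

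The pair $(Z,\Delta_Z-\frac15E)$ is sub-klt. By \eqref{crepant} and Bertini's theorem on a log resolution of the base ideal, so is $(Z,\Delta'+\frac{200}{nj}\Theta_Z)$ on $Z^\circ$. This property is preserved by averaging over $G$, and it descends to $Y$ by \cite[5.20]{KM}. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{divisors}, $P$ is pseudoeffective, so $K_Y$ is big. Suppose that $K_Y$ is not ample. The divisor $K_Y+t\lambda$ is ample for $t\gg0$. Let $a\ge0$ be minimal such that $K_Y+a\lambda$ is nef. By the rationality and base point free theorems, $a\in\Q$ and $K_Y+a\lambda$ defines a birational morphism $\gamma\colon Y\to Y_0$ which contracts some curve.

Let $C$ be any contracted curve. Then $\lambda\cdot C>0$, because $K_Y$ is ample over $\XS$, and
\begin{equation}\label{negative}
K_Y\cdot C\le0,\qquad P\cdot C\le-\frac n4\,\lambda\cdot C<0 .
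\end{equation}
By Lemma \ref{divisors} (i) for small $H$, the curve $C$ is disjoint from $X$. So it maps onto the closure of a $1$-cusp. This cusp is the modular curve of a finite index subgroup of $SL(2,\Z)$, on which $\lambda$ is the bundle of weight one. Hence $\lambda\cdot C\ge\frac1{12}$.

Fix $y\in Y_0$ with $\dim\gamma^{-1}(y)>0$. This fiber is finite over the boundary of $\XS$, so it is a union of finitely many curves, each of which meets $Y^\circ$. Put $s:=200/n$. Choose $H$ such that $sH\cdot C<1$ for each of these curves, and take $\Theta$ as in Lemma \ref{divisors} (ii).

Consider the log canonical thresholds of the ideal $\mathfrak{m}_y\OO_Y$ with respect to $(Y,s\Theta)$ at the generic points of these curves. Let $c>0$ be the smallest one, attained at $C$. Take an integer $m>c$ and general hyperplane sections $H_1,\dots,H_m$ of $Y_0$ through $y$. Then the pair $(Y,\,s\Theta+\frac cm\sum_i\gamma^*H_i)$ is log canonical at the generic point of $C$, and has $C$ as a log canonical center.

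In this situation, with no condition at the other points of $C$, \cite[Theorem 1.2]{FH} says that the log canonical class pulls back to the normalization of $C$ as the sum of the canonical class, an effective divisor and a nef divisor. So its degree is at least $-2$. Since $\gamma^*H_i\cdot C=0$, \eqref{negative} gives
\[-2\le K_Y\cdot C+s(P+H)\cdot C\le-50\,\lambda\cdot C+1\le-\frac{50}{12}+1,\]
a contradiction.
\end{proof}

\begin{Cor}[Local special reflective modular forms]\label{forms}
Let $n\ge n_0$, and let $j$ be sufficiently divisible.
\begin{enumerate}[(i)]
\item The $j$-canonical forms of a smooth projective model of $X$ embed $X$ into projective space.
\item For every $z\in\D$ there is a cusp form for $\Gamma$ of weight $4nj/5$ whose divisor is at least $jR$, and is equal to $jR$ near $z$.
\end{enumerate}
\end{Cor}

\begin{proof}
Part (i) follows from Theorem \ref{main}. For (ii), apply Lemma \ref{divisors} (i) to $H=\varepsilon K_Y$ with $\varepsilon$ small, and add a multiple of the semiample class $\lambda$. We find that $j(K_Y-\frac n5\lambda)$ has no base point in $X$. Its sections are modular forms of weight $4nj/5$ which vanish along $jR$ and $j\Delta$.
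\end{proof}

We end this section with a problem.

\begin{Prob}
Find the least possible $n_0$. Does Theorem \ref{main} hold for ball quotients of large dimension, which can have non-canonical singularities in the interior?
\end{Prob}

\section{Construction of reflective potentials}\label{Pot.sec}

We prove Theorem \ref{potential}. The letters $C,c$ denote positive absolute constants. We use the parameters
\[J\gg1,\qquad \eta\ll1,\qquad \eta'\ll1,\qquad \delta\ll1,\qquad A\gg1,\qquad n_0\gg1,\]
chosen in this order, each in terms of the preceding ones only. A constant $C_J$ may depend on $J$, and a constant $C_\delta$ on $J$ and $\delta$. None of these depends on $n$, $L$ or $\Gamma$.

\subsection{Preparation - Levi forms}

Represent a point of $\D$ by $z$ with $(z,\bar z)=1$, and put $w(x):=(x,z)$ for $x\in V$. The phase of $z$ is at our disposal. The majorant $\|x\|^2:=4|w(x)|^2-(x,x)$ is Euclidean, and $|(x,x')|\le\|x\|\|x'\|$. We also have $(x,x)\le2|w(x)|^2$.

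A tangent vector is a vector $v\in V_\C$ orthogonal to $z$ and $\bar z$. Put $|v|^2:=-(v,\bar v)$ and $v(x):=(x,v)$. We write $\partial F$ and $\LL F$ for the derivative and the Levi form of a function $F$ in the direction $v$. The form $\omega$ corresponds to $|v|^2$, and where $w(x)\ne0$,
\begin{equation}\label{basic}
\partial\log|w(x)|^2=v(x)/w(x),\qquad \LL\log|w(x)|^2=|v|^2 .
\end{equation}

Let $U\subset V$ be a negative semidefinite subspace, and let $\bar U$ be its quotient by the radical, with the Euclidean form $-(\ ,\ )$. The projection of $x\in U$ to $\langle\re z,\im z\rangle^\perp$ has squared length $-(x,x)+2|w(x)|^2$. Hence we can write
\begin{equation}\label{decomp}
v(x)=v_0(x)+\alpha\re w(x)+\beta\im w(x)\qquad(x\in U),
\end{equation}
where $\alpha,\beta\in\C$ and $v_0$ is a complex valued linear form on $\bar U$ with
\[|v_0|^2\le p:=|v|^2-\tfrac12|\alpha|^2-\tfrac12|\beta|^2 .\]
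We also put $\tilde p:=p+\frac12|\beta|^2$. If $e\neq0$ lies in the radical and $w(e)$ is real, then $\alpha=v(e)/w(e)$, and \eqref{basic} gives
\begin{equation}\label{inverse}
\LL\bigl(-|w(e)|^{-1}\bigr)=\tfrac12\,|w(e)|^{-1}\,\tilde p .
\end{equation}

Let $I=\langle e,e'\rangle$ be an isotropic plane. Then $w\colon I\to\C$ is bijective. Put $\area(e\wedge e'):=|\im(w(e')\overline{w(e)})|$. A \emph{height} of $I$ is a function $h=1/\area(N)$ with $0\ne N\in\bigwedge^2I$. The function $y_e:=1/(h|w(e)|^2)$ is a constant multiple of $\im(w(e')/w(e))$, so it is pluriharmonic. For $U=I^\perp$ the decomposition \eqref{decomp} is unique, and $|v_0|^2=p$. If $w(e)$ is real, differentiating $w(e')/w(e)$ and using \eqref{basic}, we get
\begin{equation}\label{hy}
\partial\log y_e=-\frac{\alpha+i\beta}{2},\quad \partial\log h=-\frac{\alpha-i\beta}{2},\quad \LL y_e=0,\quad \LL h=-hp .
\end{equation}

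\subsection{Preparation - neighborhoods of cusps}

We need a version of Shimizu's lemma which is uniform in $n$ and $L$. We regard $x\otimes x'$ as the endomorphism $y\mapsto(x',y)x$, and put $x\wedge x':=x\otimes x'-x'\otimes x$. Call $x\in V$ \emph{integral} if $x\otimes x\in L\otimes L^\vee$. Call $N\in\bigwedge^2V$ \emph{integral} if $N\otimes N\in L\otimes L\otimes L^\vee\otimes L^\vee$. Integral elements form a discrete set and lie on rational lines. On each rational line they are the $\pm\sqrt m\,x_0$ with $m\in\Z_{\ge0}$, for a \emph{minimal} one $x_0$.

\begin{Lem}\label{integral}
\begin{enumerate}[(i)]
\item Roots are integral. If $r$ and $r+e$ are roots and $(e,e)=0$, then $\sqrt2\,e$ is integral.
\item If $x,x',N,N'$ are integral, then so are $x\wedge x'$ and $Nx$, and $(x,x')^2$ and $(N,N')^2$ are integers. A decomposable bivector which preserves $L$ is integral.
\item Let $N$ be integral, and let $N'\in\bigwedge^2V$ be integral or preserve $L$. If $N'N=a\,e\otimes e$ with $e$ minimal integral, then $a^2\in\Z$.
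\end{enumerate}
\end{Lem}

\begin{proof}
For (i), use $\sigma_r-1=r\otimes r$ and $(\sigma_{r+e}\sigma_r-1)^2=2e\otimes e$. The first sentence of (ii) follows by tensoring and contracting factors $L$ with factors $L^\vee$. The second follows from the Pl\"ucker relation $N_{12}N_{34}=N_{13}N_{24}-N_{14}N_{23}$, where the indices denote tensor positions. In (iii), the same contractions put $a^2e^{\otimes4}$ in a tensor product of two copies of $L$ and two of $L^\vee$, and $e^{\otimes4}$ is primitive there.
\end{proof}

Let $I$ be a rational isotropic plane, and let $N_I\in\bigwedge^2I$ be minimal integral. Put $h_I:=1/\area(N_I)$ and $y_I:=\max y_e$, where $e$ runs over the nonzero integral vectors of $I$. For a lattice $\Lambda\subset I$ of rank two, let $h_\Lambda$ be the inverse covolume of $w(\Lambda)$, and put $y_\Lambda:=\max_{0\ne\mu\in\Lambda}1/(h_\Lambda|w(\mu)|^2)$. In both cases, two non-proportional vectors $e,e'$ of the set in question satisfy $\area(e\wedge e')\ge1/h$, so $y_ey_{e'}\le1$. Thus $y$ is locally a single $y_e$ wherever $y>1$.

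Fix a constant $y_0>2$ and a smooth function $y\mapsto\hat y$ which is constant for $y\le2$ and equal to $y$ for $y\ge y_0$, such that the second derivative of $\log\hat y$ with respect to $\log y$ lies in $[0,1]$. Then $\max(1,y)\le\hat y\le y_0\max(1,y)$. The functions $\hat y_I$ and $\hat y_\Lambda$ are smooth on $\D$, and \eqref{hy} gives
\begin{equation}\label{yhat}
|\LL\hat y|\le C|v|^2,\qquad \LL\log(h/\hat y)\ge-|v|^2 .
\end{equation}
We call $d_I:=\sqrt{h_I/\hat y_I}$ the \emph{depth} of a point in the cusp $I$.

\begin{Lem}\label{cusps}
\begin{enumerate}[(i)]
\item Let $e,e'$ be non-proportional integral isotropic vectors with $|w(e)|,|w(e')|\le\varepsilon$. Suppose that they span an isotropic plane $I$, which is automatic if $\varepsilon<\frac12$. Then $d_I\ge1/(\varepsilon\sqrt{y_0})$.
\item If $d_I>10$, every integral $x$ with $\|x\|\le5$ lies in $I^\perp$. In particular, it lies in $I$ if it is isotropic.
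\item The sets $\{d_I>10\}$ are pairwise disjoint.
\end{enumerate}
\end{Lem}

\begin{proof}
(i) If $\varepsilon<\frac12$, then $|(e,e')|<1$, so $(e,e')=0$. We may assume that $e$ is the shortest integral vector of $I$. From $1/h_I\le\varepsilon|w(e)|$ we get $h_I\ge\varepsilon^{-2}$ and $h_I/y_I\ge\varepsilon^{-2}$.

(ii) The operator norm of $N_I$ for the majorant is $4/h_I$. If $x\notin I^\perp$, then $N_Ix$ is a nonzero integral vector of $I$. So $2/\sqrt{h_Iy_I}\le4\|x\|/h_I$, and $\|x\|\ge d_I/2$.

(iii) Suppose $d_I,d_{I'}>10$ with $I\ne I'$. Then $|(N_I,N_{I'})|\le16/(h_Ih_{I'})<1$, so the pairing between $I$ and $I'$ is degenerate. As both are maximal isotropic, $I\cap I'$ is a line. Let $e$ be its minimal integral vector. Then $N_{I'}N_I=a\,e\otimes e$ with $a\ne0$, and Lemma \ref{integral} (iii) gives $4|w(e)|^2\le16/(h_Ih_{I'})$. Since $|w(e)|^2\ge(h_Iy_Ih_{I'}y_{I'})^{-1/2}$, we get $d_Id_{I'}\le4$, a contradiction.
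\end{proof}

\subsection{Preparation - roots near a point}

\begin{Lem}\label{near}
There is an absolute $\delta_0>0$ such that, at every point of $\D$, the roots with $|w(r)|^2\le\delta_0$ span a negative semidefinite subspace.
\end{Lem}

\begin{proof}
Let $\delta_0\le\frac14$, and let $r_1,\dots,r_m$ be a minimal set of such roots whose span contains a positive vector. By minimality they are independent and span a nondegenerate space of signature $(1,m-1)$. The dual basis vectors have nonnegative norm, again by minimality. For $m\ge3$ they are therefore the vertices of a hyperbolic simplex of finite volume, whose facets lie on the mirrors of the $r_i$.

The $\sigma_{r_i}$ preserve a lattice in this space. So they generate a discrete reflection group, and it has a chamber inside the simplex. Reflection groups of finite covolume do not exist in hyperbolic spaces of dimension greater than $995$ \cite{Vin, Pro, Kho}. Hence $m\le996$.

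The numbers $(r_i,r_j)$ are bounded by $3$ and have integral squares. So only finitely many Gram matrices occur, and each has an eigenvalue at least $\varepsilon_0$, for an absolute $\varepsilon_0>0$. But $x=\sum a_ir_i$ satisfies $(x,x)\le2|w(x)|^2\le2m\delta_0\sum a_i^2$. This is impossible if $\delta_0<\varepsilon_0/2000$.
\end{proof}

Let $U$ be a rational negative semidefinite subspace. We divide $(\Phi\cap U)/\pm$ into pieces, as in the theory of extended affine root systems (cf.\ \cite{Saito}). The image of $\Phi\cap U$ in $\bar U$ is stable under its reflections, and its angles $\phi$ satisfy $4\cos^2\phi\in\Z$. So it is the set of roots, rescaled to equal length, of a Weyl group.

Let $k_0\ge101$ be an absolute constant, to be fixed in Lemma \ref{block}. For $k\ge k_0$, consider an irreducible component of type $A_{k-1}$, or the subsystem $D_k$ of a component of type $B_k$ or $D_k$. The set $\bb$ of roots above it, up to sign, is called a \emph{block of size $k$}. Lift the simple roots to $\Phi$, and note that the sum of two roots with product $1$ is a root. It follows that
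\[\bb=\{\epsilon_i-\epsilon_j+\mu\}\quad\text{or}\quad\bb=\{\epsilon_i\pm\epsilon_j+\mu\}\qquad(1\le i<j\le k,\ \mu\in\Lambda)\]
for a subgroup $\Lambda$ of the radical. Here the $\epsilon_i\in U$ are the usual coordinate vectors, with $\sum\epsilon_i=0$ in the first case.

The set of roots above any remaining element of $\bar U$ is stable under $(r,r')\mapsto2r-r'$. So it is a union of at most four cosets $r+\Lambda$, where $\Lambda$ is twice the group generated by its differences. We call such a coset $\st$, up to sign, a \emph{string}.

In both cases $\sqrt2\,\Lambda$ consists of integral vectors, so $w(\Lambda)\subset\C$ is discrete. If $U=I^\perp$, then $\Lambda$ has rank two, because $\Gamma$ contains a lattice of the unipotent radical at $I$. Put $p_\bb:=\sum_i|v_0(\epsilon_i)|^2\le p$ and $p_\st:=|v_0(r)|^2$. Strings come from components of bounded rank, or from the $k$ mutually orthogonal roots of $B_k$ outside $D_k$. Hence
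\begin{equation}\label{count}
\sum_\bb k\le1.01\,n,\qquad\#\{\text{strings}\}\le Cn,\qquad\sum_\bb p_\bb+\sum_\st p_\st\le Cp .
\end{equation}

\subsection{Truncated logarithms}

Let $g_0$ be the convolution square of a nonzero smooth radial nonincreasing function on $\C$, supported in $|\zeta|<\frac12$. Put
\[g(\zeta):=\int_0^1g_0(\zeta/t)\,t^{11}dt,\qquad g_*(\zeta):=\int_0^1g_0(\zeta/t)\,t^{7}dt .\]
Regard $g$ as a function of $s=|\zeta|^2$, and put $\theta:=-dg/ds$. This function is nonnegative, is of class $C^4$ on $[0,\infty)$, and vanishes for $s\ge1$. Also $\theta(0)>0$, and we scale $g_0$ so that $\theta(0)=1$. Write $\vartheta(\zeta):=\theta(|\zeta|^2)$. The Fourier transform of $g_0$ is nonnegative, rapidly decreasing and positive at $0$. Therefore
\begin{equation}\label{fourier}
\widehat g\asymp(1+|\xi|)^{-14},\qquad \widehat{g_*}\asymp(1+|\xi|)^{-10},\qquad |\widehat\vartheta|\le C(1+|\xi|)^{-12}.
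\end{equation}
We average over $J$ scales:
\[\theta_\delta(s):=\frac1J\sum_{j=0}^{J-1}\theta(4^js/\delta),\qquad \chi(s):=-\int_s^\infty\theta_\delta(t)\frac{dt}{t}.\]
Then $\chi(s)-\log s$ is $C^2$ on $[0,\infty)$, and $-C\log^+(\delta/s)\le\chi(s)\le0$.

Let $\psi>0$ be a smooth function and $x\in U$. By \eqref{basic} and \eqref{decomp}, outside $x^\perp$ we have
\begin{equation}\label{levi}
\LL\,\chi(\psi|w(x)|^2)=\theta_\delta(|\zeta|^2)\,Q+\theta_\delta'(|\zeta|^2)\,|a+\alpha'\re\zeta+\beta'\im\zeta|^2,
\end{equation}
where $\zeta=\sqrt\psi\,w(x)$, $a=\sqrt\psi\,v_0(x)$ and
\[Q=|v|^2+\LL\log\psi,\qquad\alpha'=\alpha+\partial\log\psi,\qquad\beta'=\beta+i\,\partial\log\psi .\]
As a current, the Levi form has the additional term $[x^\perp]$. These terms add up to $[R]$ below, and we omit them from the notation.

\begin{Lem}[Strings]\label{string}
Let $\mathcal{P}\subset\C$ be a point or an arithmetic progression with real difference. Suppose that it has at most $M$ points in the disc $|\zeta|\le\sqrt\delta$, where $M\ge1$. For $Q\in\R$ and $a,\alpha',\beta'\in\C$, let $\Sigma$ be the sum over $\zeta\in\mathcal{P}$ of the right hand side of \eqref{levi}.
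\begin{enumerate}[(i)]
\item If $M=1$ and $Q\ge0$, then $\Sigma\ge-\frac CJ(|\alpha'|^2+|\beta'|^2)-C_\delta|a|^2$.
\item In general, $\Sigma$ differs from a number in $[0,\frac12|\alpha'|^2]$ by at most
\[\tfrac CJ|\alpha'|^2+C_JM\bigl(\bigl|Q-\tfrac12|\alpha'|^2\bigr|+|\beta'|^2\bigr)+C_\delta M|a|^2 .\]
\end{enumerate}
\end{Lem}

\begin{proof}
Summing a geometric series, we get $|s\theta_\delta'(s)|\le C/J$. This gives (i).

For (ii), write $\zeta=x+iy$. The functions
\[f_1:=\tfrac12\partial_x(x\vartheta)=\tfrac12\theta+x^2\theta',\qquad f_2:=\partial_x\vartheta,\qquad f_3:=\partial_x(y\vartheta)\]
are $C^2$ and have integral zero on horizontal lines. We sum them over the rescaled progression $2^j\delta^{-1/2}\mathcal{P}$, whose step we call $t_j$. If $t_j\le2$, the sums are $O(t_j)$ by Poisson summation. If $t_j>2$, or if $\mathcal{P}$ is a point, only the point $\zeta_j$ nearest to the origin contributes. Then $f_1(\zeta_j)$ is $\frac12+O(|\zeta_j|^2)$ if $|\zeta_j|<1$, and is $0$ otherwise.

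So the sums of $f_2$ and $f_3$ are bounded. The errors in the sums of $f_1$ form two geometric series in $j$, so the average of these sums is within $C/J$ of $[0,\frac12]$.

Now write $Q=\frac12|\alpha'|^2+(Q-\frac12|\alpha'|^2)$ and expand the square in \eqref{levi}. The coefficient of $|\alpha'|^2$ is this average. The cross terms between $\alpha'x$ and $a+\beta'y$ are given by $f_2$ and $f_3$, so they are at most
\[|\alpha'|(C|\beta'|+C_\delta|a|)\le\tfrac1J|\alpha'|^2+C_J|\beta'|^2+C_\delta|a|^2 .\]
We bound the remaining terms one point at a time.
\end{proof}

A block consists of about $k^2$ cosets of $\Lambda$. The next lemma says that the loss it causes is only linear in $k$.

\begin{Lem}[Blocks]\label{block}
Let $k_0$ be large enough, and let $\bb$ be a block of size $k$ with group $\Lambda$. Put $M:=\#\{\mu\in\Lambda\mid|w(\mu)|^2\le\delta\}$. Then
\[\sum_{r\in\bb}\LL\chi(|w(r)|^2)\ge-\frac{3k}{5}\Bigl(|v|^2+\sum_{0\ne\mu\in\Lambda}\LL\chi(|w(\mu)|^2)\Bigr)-C_\delta Mp_\bb .\]
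\end{Lem}

\begin{proof}
It suffices to treat each of the $J$ scales separately. Multiply $w$ and $v_0$ by $2^j\delta^{-1/2}$, identify $\Lambda$ with its image in $\C$, and replace $M$ by the number of its points in the unit disc, which is no larger. Any unit disc contains at most $CM$ points of a coset of $\Lambda$.

Put $\ell(\zeta):=\alpha x+\beta y$ and $\partial_\ell:=\alpha\partial_x+\beta\partial_y$. Formula \eqref{levi} becomes
\[\HH(\zeta,a):=\vartheta(\zeta)\,p+f(\zeta)+\re\bigl(\bar a\,\partial_\ell\vartheta(\zeta)\bigr)+\theta'(|\zeta|^2)|a|^2,\]
where
\[f:=\tfrac12(|\alpha|^2+|\beta|^2)\theta+|\ell|^2\theta'=-\tfrac14(\bar\alpha\partial_x+\bar\beta\partial_y)\partial_\ell\,g .\]
Thus $\widehat f=\frac14|\ell(\xi)|^2\widehat g\ge0$. By \eqref{fourier},
\begin{equation}\label{dom}
|\widehat{\partial_\ell\vartheta}|^2\le C\widehat f\,\widehat{g_*},\qquad\widehat f(\xi)\le C\widehat f(2\xi).
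\end{equation}
For a kernel $F$, put $F_\Lambda(\zeta):=\sum_{\mu\in\Lambda}F(\zeta+\mu)$. By Poisson summation, $F_\Lambda(\zeta)=\int\widehat F(\xi)e^{i\xi\cdot\zeta}d\xi$, where we integrate over the annihilator of $\Lambda$ against a Haar measure.

\emph{Step 1.} Take finitely many points $\zeta_i$ and numbers $a_i$, and put
\[\Psi:=\sum_{i,j}\HH_\Lambda(\zeta_i-\zeta_j,a_i-a_j),\qquad|a|^2:=\sum_i|a_i|^2,\]
where $\Psi$ includes the diagonal terms. Let $m$ be the largest number of pairs $(i,\mu)$ with $\zeta_i+\mu$ in one unit disc. We estimate the four terms of $\HH$ in turn.

Fix a small disc size such that $\vartheta(\zeta-\zeta')\ge\frac12$ for $\zeta,\zeta'$ in one such disc. Some disc of this size contains $cm$ of the pairs, and they involve at least $cm/M$ indices $i$. So the first term contributes at least $cm^2p/M$. The second contributes
\[\EE:=\int\widehat f\,|S|^2d\xi\ge0,\qquad S(\xi):=\sum_ie^{i\xi\cdot\zeta_i}.\]
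As $\partial_\ell\vartheta$ is odd, the third contributes $2\re\sum_{i,j}\bar a_i(\partial_\ell\vartheta)_\Lambda(\zeta_i-\zeta_j)$. By \eqref{dom} and the Cauchy-Schwarz inequality, its absolute value is at most
\[C\EE^{1/2}\Bigl(\sum_{i,j}\bar a_ia_j\,(g_*)_\Lambda(\zeta_i-\zeta_j)\Bigr)^{1/2}\le C(\EE m)^{1/2}|a| .\]
The fourth has absolute value at most $Cm|a|^2$. Therefore
\[\Psi\ge\tfrac12\EE+cm^2p/M-Cm|a|^2 .\]
In our applications $|a|^2\le C_\delta p_\bb$. Since $p_\bb\le p$, completing the square in $m$ gives, with a smaller $c$,
\begin{equation}\label{energy}
\Psi\ge\tfrac12\EE+cm^2p/M-C_\delta Mp_\bb .
\end{equation}

\emph{Step 2.} The expression in parentheses in the lemma corresponds to
\[\HH_0:=\HH_\Lambda(0,0)=\vartheta_\Lambda(0)p+f_\Lambda(0)\ge cMp+f_\Lambda(0)\ge0 .\]
In type $A$, take $\zeta_i=w(\epsilon_i)$ and $a_i=v_0(\epsilon_i)$. The sum over the block is $\frac12\Psi-\frac k2\HH_0$, so \eqref{energy} proves the lemma.

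In type $D$, apply Step 1 to the $2k$ pairs $\pm(\zeta_i,a_i)$. The sum over the block is
\[\tfrac14\Psi-\tfrac k2\HH_0-\tfrac12\sum_{i=1}^k\HH_\Lambda(2\zeta_i,2a_i).\]
We bound the four terms of the last sum from above.
\begin{itemize}
\item Splitting $\Lambda$ into cosets of $2\Lambda$, we see that the first is at most $Cmp$. This is at most $\frac c2m^2p/M+C\HH_0$, with $c$ as in \eqref{energy}.
\item The second is $\frac12\int\widehat f(\xi)S(2\xi)d\xi$. Doubling pushes the Haar measure forward to a measure bounded by it. So by \eqref{dom} this term is at most $C(f_\Lambda(0)\EE)^{1/2}\le\frac14\EE+C\HH_0$.
\item By \eqref{dom} we have $|(\partial_\ell\vartheta)_\Lambda|^2\le CMf_\Lambda(0)$. So the third is at most $C(kM\HH_0)^{1/2}|a|\le\frac k{10}\HH_0+CM|a|^2$.
\item The fourth is at most $CM|a|^2$.
\end{itemize}
With \eqref{energy}, the sum over the block is at least $-(\frac k2+\frac k{20}+C)\HH_0-C_\delta Mp_\bb$. As this $C$ is absolute, it suffices to take $k_0\ge20C$.
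\end{proof}

\subsection{The potential, Part I - away from the $1$-cusps}

Put $T:=22y_0$, and let $\Omega\subset\D$ be the open set where $d_I<4T$ for all $I$. Let $\sigma$ be the minimum of $|w(e)|$ over all nonzero integral isotropic vectors $e$. Fix a smooth convex function $\kappa$ with $\kappa(t)=0$ for $t\le20y_0$ and $\kappa(t)=t-21y_0$ for $t\ge T$. Define
\[\Xi:=\kappa\bigl(\sqrt{h_I\hat y_I}\bigr)\ \text{ on }\{d_I>10\},\qquad\Xi:=\kappa(1/\sigma)\ \text{ outside these sets}.\]
The two formulas agree for $10<d_I<14$. Indeed, if either is nonzero there, then $\hat y_I>y_0$ and $1/\sigma=\sqrt{h_Iy_I}$, by Lemma \ref{cusps} (ii). Where all depths are less than $14$ and $1/\sigma\ge20y_0$, the shortest vector is unique up to sign, by Lemma \ref{cusps} (i). Hence $\Xi$ is smooth.

On $\Omega$ we have $\LL(-\Xi)\ge-C|v|^2$. For the second formula this follows from \eqref{inverse}. For the first it follows from \eqref{hy} and \eqref{yhat}, because $\sqrt{h\hat y}$ is concave, is increasing in $h$, and has derivative at most $2T$ in $\hat y$. In both cases $\kappa''$ contributes a bounded term. Put
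\[u_0:=\sum_{r\in\Phi/\pm}\chi(|w(r)|^2)-\eta n\,\Xi .\]

\begin{Prop}\label{partI}
On $\Omega$ we have $\LL u_0\ge-\frac34n|v|^2$.
\end{Prop}

\begin{proof}
Fix a point of $\Omega$. Let $U$ be spanned by the roots with $|w(r)|^2\le\delta$, together with a shortest integral isotropic vector $e$ if $\sigma\le3\sqrt\delta$. Such an $e$ is orthogonal to these roots by Lemma \ref{integral} (ii). So $U$ is negative semidefinite by Lemma \ref{near}. We apply Lemmas \ref{string} and \ref{block} to $U$, with $\psi=1$.

If $\sigma>3\sqrt\delta$, then $M=1$ for all strings and blocks. By Lemma \ref{string} (i), Lemma \ref{block} and \eqref{count},
\[\LL u_0\ge-(0.61n+Cn/J+C\eta n+C_\delta)|v|^2 .\]

Suppose $\sigma\le3\sqrt\delta$, and make $w(e)$ real. As the depths are bounded and $\delta$ is small, Lemma \ref{cusps} shows that $\Xi=|w(e)|^{-1}-21y_0$ near our point. It also shows that every $\mu\in\Lambda$ with $|w(\mu)|\le2\sqrt\delta$ is proportional to $e$. So only one horizontal progression in each string contributes, and we may take $M=C\sqrt\delta/\sigma$ throughout. Lemma \ref{string} (ii) applies to each string. It also bounds the expression in parentheses in Lemma \ref{block} by $(1+C/J)|v|^2+C_JM\tilde p$. With \eqref{inverse} and \eqref{count}, we get
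\[\LL u_0\ge-(0.61n+Cn/J)|v|^2+\Bigl(\frac{\eta n}{2}-C_J\sqrt\delta\,n-C_\delta\Bigr)\frac{\tilde p}{\sigma}.\]
In both cases the assertion follows from the order in which the parameters are chosen.
\end{proof}

\subsection{The potential, Part II - near a $1$-cusp}

Fix $I$, and use the blocks and strings of $U=I^\perp$. By Lemma \ref{cusps} (ii), they contain all roots with $|w(r)|\le1$ at points where $d_I>10$. For each of their lattices put
\[S_\Lambda:=\sqrt{h_\Lambda\hat y_\Lambda+h_\Lambda^2}.\]
A reduced basis of $w(\Lambda)$ has squared lengths at most $2\hat y_\Lambda/h_\Lambda$. So by Lemma \ref{cusps} (i) there is an absolute $T'$ such that $h_\Lambda/\hat y_\Lambda\le T'$ wherever $d_I<4T$. Fix a smooth convex function $F$ with $F=0$ on $(-\infty,\log T']$ and $F'=1$ on $[1+\log T',\infty)$, and put $\psi_\Lambda:=\exp F(\log(h_\Lambda/\hat y_\Lambda))$.

We shrink the truncation for strings, and add isotropic vectors to blocks:
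\begin{align*}
u_\st&:=\sum_{r\in\st}\chi(\psi_\Lambda|w(r)|^2)-\eta'S_\Lambda,\\
u_\bb&:=\sum_{r\in\bb}\chi(|w(r)|^2)+\frac{3k}{5}\sum_{0\ne\mu\in\Lambda}\chi(|w(\mu)|^2).
\end{align*}

\begin{Lem}\label{pieces}
We have
\begin{align*}
\LL u_\bb&\ge-\tfrac35k|v|^2-C_\delta(1+S_\Lambda)p_\bb,\\
\LL u_\st&\ge-C(1/J+\eta')|v|^2-C_\delta(1+S_\Lambda)p_\st .
\end{align*}
\end{Lem}

\begin{proof}
We drop the index $\Lambda$. The lattice $w(\Lambda)$ has covolume $1/h$ and minimum $(hy)^{-1/2}$. So it has at most $C(1+S)$ points in the unit disc, and the first inequality is Lemma \ref{block}.

For a string, note that $1\le\psi\asymp1+h/\hat y$. The function $S$ is concave in $(h,\hat y)$, is increasing in $h$, and has derivative at most $\frac12$ in $\hat y$. So $\LL(-S)\ge-C|v|^2$. By \eqref{yhat} we have $Q\ge0$ in \eqref{levi}, and also $|\alpha'|,|\beta'|\le C|v|$. If $\psi>4\delta hy$, at most one root of the string contributes, and Lemma \ref{string} (i) gives the assertion.

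Suppose $\psi\le4\delta hy$. As $\delta$ is small, this forces $y>y_0$, so $\hat y=y$. Make the shortest vector of $w(\Lambda)$ real. The horizontal lines of $\sqrt\psi\,w(\Lambda)$ are at distance $\sqrt{\psi y/h}\ge c$ from each other, so only one of them meets the disc. Thus Lemma \ref{string} (ii) applies with $M=C\sqrt{\delta hy/\psi}$, and $M|a|^2\le CSp_\st$. By \eqref{hy},
\begin{gather*}
\alpha'=\alpha+iF'\beta,\qquad\beta'=(1-F')\beta,\\
Q-\tfrac12|\alpha'|^2=(1-F')\tilde p+\bigl(F''+\tfrac12F'(1-F')\bigr)|\beta|^2 .
\end{gather*}
If $\log(h/y)\ge1+\log T'$, the middle error term in Lemma \ref{string} (ii) vanishes. Otherwise it is at most $C_J\sqrt{\delta hy}\,\tilde p$. In that case $h/y$ is bounded, and \eqref{hy} gives
\[\LL(-S)=h\frac{\partial S}{\partial h}\,p+\frac{\sqrt{hy}}{4(1+h/y)^{3/2}}|\beta|^2\ge c\sqrt{hy}\,\tilde p .\]
So the error is absorbed by $\eta'\LL(-S)$, since $\delta$ is chosen after $J$ and $\eta'$.
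\end{proof}

Let $\exp N$ generate $\Gamma\cap\exp\bigwedge^2I$, and put $h_\Gamma:=1/\area(N)$. Let $h_*$ be the largest among the heights $h_\Gamma$ and $h_\Lambda$, which are all proportional. By Lemma \ref{integral}, $h_*\le2h_I$. Summing over all strings and blocks, put
\begin{gather*}
W:=A\Bigl(\sum h_\Lambda\hat y_\Lambda+A^4h_*^2\Bigr)^{1/2},\\
u_I:=\sum_\st u_\st+\sum_\bb u_\bb-W-\eta n\,(2T\hat y_I-21y_0).
\end{gather*}

\begin{Prop}\label{partII}
We have $\LL u_I\ge-\frac34n|v|^2$.
\end{Prop}

\begin{proof}
Put $y_*:=\sum(h_\Lambda/h_*)\hat y_\Lambda$. It is a sum of at most $Cn$ terms with constant coefficients in $(0,1]$. The function $W=A\sqrt{h_*(y_*+A^4h_*)}$ is concave in $(h_*,y_*)$, with $h_*\partial W/\partial h_*\ge W/2$ and $0\le\partial W/\partial y_*\le1/(2A)$. By \eqref{hy} and \eqref{yhat},
\[\LL(-W)\ge\tfrac12Wp-\tfrac{Cn}{A}|v|^2 .\]
Lemma \ref{pieces} and \eqref{count} now give
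\[\LL u_I\ge-\bigl(0.61n+Cn(\tfrac1J+\eta+\eta'+\tfrac1A)+C_\delta\bigr)|v|^2+\bigl(\tfrac12W-C_\delta\max S_\Lambda\bigr)p .\]
The last term is nonnegative, because $W\ge AS_\Lambda$ for every $\Lambda$.
\end{proof}

\subsection{Proof of Theorem \ref{potential}}

\subsubsection*{Gluing}
Consider the shell $T<d_I<4T$. There $\psi_\Lambda=1$ and $\Xi=d_I\hat y_I-21y_0$. Hence
\[u_I-u_0=\eta n\,\hat y_I(d_I-2T)-\Bigl(W+\eta'\sum_\st S_\Lambda+\sum_\bb\frac{3k}{5}\sum_{0\ne\mu\in\Lambda}\bigl|\chi(|w(\mu)|^2)\bigr|\Bigr).\]
On the shell, $h_*\le C\hat y_I$ and $h_\Lambda y_\Lambda\le2h_Iy_I\le C\hat y_I^2$. By Lemma \ref{cusps} (i), the $\mu\in\Lambda$ with $|w(\mu)|^2\le\delta$ lie on one line, so the sum over $\mu$ is at most $C\sqrt{\delta h_\Lambda y_\Lambda}$. Thus the expression in parentheses lies between $0$ and
\[C\bigl(A\sqrt n+A^3+\eta'n+\sqrt\delta\,n\bigr)\hat y_I\le\eta n\,\hat y_I .\]
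It follows that $u_I\le u_0$ for $T<d_I<2T$, and $u_I\ge u_0$ for $3T<d_I<4T$.

By Lemma \ref{cusps} (iii), we can therefore define $u$ to be $u_0$ where all depths are less than $2T$, to be $\max(u_0,u_I)$ on the shell of $I$, and to be $u_I$ where $d_I>3T$. This function is $\Gamma$-invariant and nonpositive. Propositions \ref{partI} and \ref{partII} show that it satisfies Definition \ref{def} (i) with $t=3n/4$.

\subsubsection*{Condition {\rm(ii)}}
A component of $\Delta$ corresponds to a ray of a fan \cite{AMRT}. Its primitive generator has the form $N=e\wedge x$, with $\exp N\in\Gamma$, $e$ isotropic, $x\in e^\perp$ and $(x,x)\in\{0,1\}$. Near a general point of the component, the interior is covered by the paths $z(t)=\exp(itN)z_0$, with $z_0$ in a compact set and $t\gg0$. On these paths, $\log|q|^2=-4\pi t+O(1)$.

If $(x,x)=0$, put $I=\langle e,x\rangle$. Computing $(z(t),\overline{z(t)})$, we find
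\begin{equation}\label{height}
h_\Gamma(z(t))=h_\Gamma(z_0)+4t,
\end{equation}
while $\hat y_I$ is constant. So for large $t$ we have $u=u_I\le-A^3h_\Gamma\le-4\pi t$.

If $(x,x)=1$, then $e$ is integral, as $(\exp N-1)^2=-e\otimes e$. The same computation gives $|w(e)|^{-1}=\sqrt2\,t+O(1)$. Since $\Xi\ge\kappa(1/\sigma)$, we get $u_0\le-\eta nt+O(1)$.

It remains to bound $u_I$ when $d_I(z(t))>T$ for some $I$. Then $e\in I$ by Lemma \ref{cusps} (ii). Rescale $e$ to be minimal integral, and $x$ inversely, and write $N_I=e\wedge e'$. Then $NN_I=-(x,e')\,e\otimes e$, and $(x,e')\ne0$ because $x$ is positive. As $2N=\exp N-\exp(-N)$ preserves $L$, Lemma \ref{integral} (iii) gives $|(x,e')|\ge\frac12$. Now $y_e(z(t))=y_e(z_0)+|(x,e')|t\ge t/2$, so $u_I\le-\eta nt+O(1)$, uniformly in $I$. As $\eta n\ge4\pi$, condition (ii) follows.

\subsubsection*{Condition {\rm(iii)}}
We first bound $\nu_I$ from below. Consider the abelian variety covering the general fiber over $I=\langle e,e'\rangle$, on which $w(e')/w(e)$ is constant. By \eqref{height}, $\pi h_\Gamma+\log|q|^2$ is smooth across the boundary. So by \eqref{hy}, the class of $-\Delta$ is represented by the translation invariant Levi form $\pi h_\Gamma|v_0|^2$.

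The mirrors of a coset $r+\Lambda$ form the preimage of the lattice $w(\Lambda)/w(e)$ under the affine function $w(r)/w(e)$, whose derivative is $v_0(r)/w(e)$. Their average under translations is therefore $\pi h_\Lambda|v_0(r)|^2$. By the definition of $\nu_I$,
\begin{equation}\label{nu}
\nu_Ih_\Gamma|v_0|^2\ge\sum_{r+\Lambda}h_\Lambda|v_0(r)|^2\qquad\text{for all }v_0,
\end{equation}
where the sum runs over the cosets which make up $(\Phi\cap I^\perp)/\pm$. Taking $v_0$ along one root, or in the span of one block, we get
\[\nu_Ih_\Gamma\ge h_*,\qquad\nu_Ih_\Gamma\ge kh_\Lambda\ \text{ for each block of size }k .\]

Now approach a point of $\XT$ over $I$. Then $u=u_I$, the heights tend to infinity, and the lattices $\sqrt{h_\Lambda}\,w(\Lambda)$ stay in a compact family. For a string, $\psi_\Lambda|w(r)|^2$ is $|w(r)/w(e)|^2$ up to a factor bounded above and below. So the string contributes its part of $\log|f_R|^2$, minus $\eta'h_\Lambda$, up to $O(1)$.

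A block gives at most $2k^2$ sums over cosets of $\Lambda$, counted with their coefficients. In each of them, the term nearest to the origin gives its part of $\log|f_R|^2$ up to $O(\log h_\Gamma)$. The other terms are bounded in absolute value by a Riemann sum of $C\log^+(\delta/|\zeta|^2)$, hence by $C\delta h_\Lambda+o(h_\Gamma)$. Finally, $W=A^3h_*+O(1)$. By \eqref{count},
\[u\ge\log|f_R|^2-\bigl(C\delta n+C\eta'n+A^3+1\bigr)\nu_Ih_\Gamma-O(1).\]
The coefficient in parentheses is less than $n/400$ by the choice of parameters, and $\pi h_\Gamma=-\log|q|^2+O(1)$. This proves (iii), and completes the proof of Theorem \ref{potential}.\qed

\section{Examples of even unimodular lattices}\label{Ex.sec}

Let $L=II_{2,n}$ with $n\equiv2\bmod8$, and let $\Gamma=O^+(L)$. The roots are the $(-2)$-vectors of $L$.

\begin{Ex}[Failure in dimension at most $250$]
Let $34\le n\le250$. Even unimodular definite lattices without roots exist in ranks $24$, $32$ and $40$, hence in rank $n-10$. So we can write $L=II_{2,10}\oplus K$, where $K$ is negative definite and has no roots. Let $X_{10}\to X$ be the resulting finite map from the modular variety of $O^+(II_{2,10})$, whose Satake-Baily-Borel compactification is one of the Fano examples of \cite{MO}.

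If a root of $L$ has a nonzero component in $K$, then its component in $II_{2,10}$ is positive, and its mirror misses the subdomain. So $R$ restricts to the $(-2)$-divisor of $II_{2,10}$, which is the divisor of Borcherds' form of weight $252$ \cite{Bor}. Hence $K_X$ pulls back to $(n-252)\lambda$ on $X_{10}$. As $X_{10}$ contains complete curves, $X$ is not an open subset of any variety with ample canonical class. In particular, $n_0>250$. Note that $X$ is of general type for $n\ge108$ by \cite{Ma}.
\end{Ex}

\begin{Ex}[Naked cusps]
Let $n\ge n_0$. A $1$-cusp $I$ is naked in the sense of \cite{MO} if and only if the definite lattice $(I^\perp\cap L)/(I\cap L)$ has no roots. In this case $B$ misses the boundary divisor $\Delta_I\subset\XT$ over the cusp. So $K_{\XT}$ is relatively ample there, and $Y=\XT$ over $I$.

Otherwise, take a root $r\in I^\perp$. All vectors of $r+(I\cap L)$ are roots, and $h_{I\cap L}=h_\Gamma$ by unimodularity. So \eqref{nu} gives $\nu_I\ge2$. By \eqref{Elower}, the exceptional divisor $E_1$ then contains the components of $\Delta_Z$ which dominate $\Delta_I$. We obtain the following.

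\begin{Cor}
For $L=II_{2,n}$ with $n\ge n_0$, the toroidal boundary divisor over a $1$-cusp survives on the canonical model of $O^+(L)\backslash\D$ if and only if the cusp is naked.
\end{Cor}
\end{Ex}

\end{document}
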